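\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{corollary}[thm]{Corollary}

\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\KK{{\mathbb K}}
\def\O{{\mathcal O}}
\def\E{{\mathcal E}}
\def\R{{\mathcal R}}
\def\B{{\mathcal B}}
\def\U{{\mathcal U}}
\def\G{{\mathcal G}}
\def\V{{\mathcal V}}
\def\T{{\mathbf T}}
\def\e{{\mathbf e}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\Hom{\operatorname{Hom}}
\def\conv{\operatorname{conv}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Gorenstein Fano threefolds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

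\begin{abstract}
We prove that Fano threefolds with canonical Gorenstein singularities are bounded over $\ZZ$. In every characteristic, including $2$, $3$ and $5$, their anticanonical rings are Cohen--Macaulay, their generic elephants have canonical singularities, and their degree is at most $72$, with equality for exactly two threefolds. It follows that canonical Enriques--Fano threefolds in odd characteristic have genus at most $17$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{Fano threefold} is a normal projective Gorenstein threefold $X$ over an algebraically closed field $k$, with canonical singularities and $-K_X$ ample. Its \emph{degree} is $d=(-K_X)^3$.

Over the complex numbers the theory of these varieties rests on two results. The first, due to Shokurov and Reid \cite{Sho,Re}, says that a general member of $|-K_X|$, called an \emph{elephant}, is a $K3$ surface with canonical singularities. The second is the bound $d\leq 72$, conjectured by Fano and Iskovskikh and proved by Prokhorov \cite{Pr1}. The threefolds with $d>64$ are classified in \cite{Pr1,Kar}, and the bound has been extended to non-Gorenstein threefolds in \cite{JZZ}. The proofs use Kawamata--Viehweg vanishing and the minimal model program.

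In characteristic $p>0$ smooth Fano threefolds are now classified, cf.\ \cite{SB,Ta} and the sequels to \cite{Ta}. For singular ones there are vanishing theorems for $H^1$ \cite{Kaw,KT}, and there are boundedness results when $p>5$, under further hypotheses \cite{Das,Sa}, or when $p$ is large \cite{Ji}. Small primes are harder. Vanishing theorems can fail \cite{To}, the general fiber of a del Pezzo fibration can be non-normal, and a Fano threefold can be covered by curves of anticanonical degree one.

Our results hold for all primes. From now on $k$ has characteristic $p>0$. As in \cite{Ta}, we use the \emph{generic} member of a linear system, which is defined over the function field of the system.

\begin{theorem}\label{thm1}
Let $X$ be a Fano threefold of degree $d$. Then:
\begin{itemize}
\item[(i)] $H^i(X,mK_X)=0$ for $i=1,2$ and all $m\in\ZZ$, and $h^0(-K_X)=\frac d2+3$;
\item[(ii)] the generic member $S$ of $|-K_X|$ is an integral normal surface with canonical singularities, $\omega_S\simeq\O_S$ and $H^1(\O_S)=0$;
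\item[(iii)] $|-2K_X|$ is base point free and $-8K_X$ is very ample.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
The degree of a Fano threefold $X$ satisfies $d\leq72$ and $d\neq68$. One has $d=72$ if and only if $X$ is isomorphic to $\PP(1,1,1,3)$ or $\PP(1,1,4,6)$.
\end{theorem}

The Hilbert polynomial of $-8K_X$ depends only on $d$. Hence the Gorenstein case of the Borisov--Alexeev--Borisov conjecture for threefolds holds with no prime inverted:

\begin{corollary}
There is a projective morphism between schemes of finite type over $\ZZ$ having every Fano threefold of positive characteristic among its geometric fibers.
\end{corollary}

We also obtain the genus bound for Enriques--Fano threefolds, proved over the complex numbers in \cite{Pr2,KLM}.

\begin{corollary}\label{cor:EF}
Assume $p\neq2$. Let $U$ be a normal projective threefold with canonical singularities containing a smooth Enriques surface $A$ as an ample Cartier divisor. Then $A^3\leq32$, that is, the genus $\frac12A^3+1$ is at most $17$.
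\end{corollary}

Theorem \ref{thm1} is proved in \S\S\ref{sec:coh}--\ref{sec:anti}. For the vanishing we use inseparable covers, following Ekedahl, Koll\'ar and Shepherd-Barron \cite{Ek,Ko1,SB}. For the elephant we adapt Shokurov's count of sections, with Ramanujam's lemma in place of vanishing. The strategy for Theorem \ref{thm2} is the following. The Frobenius trace shows that a Newton--Okounkov body of $-K_X$ has at most one interior lattice point (\S\ref{sec:NO}). This is a strong restriction provided that the body is not too thin, and we secure this by excluding pencils of surfaces of low degree (\S\ref{sec:pencils}) and covering families of lines (\S\ref{sec:lines}). Both steps need special arguments in small characteristic. Theorem \ref{thm2} and Corollary \ref{cor:EF} are proved in \S\ref{sec:proof}. The results of \cite{Pr1,Kar} are used only for complex toric varieties, as statements about reflexive polytopes.

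Two questions remain open. We do not know whether the surface $S$ in Theorem \ref{thm1} is always \emph{geometrically} canonical, nor whether the bound $72$ holds in all characteristics without the Gorenstein assumption.

\section{Generalities}

Throughout, $X$ is a Fano threefold, $H=-K_X$, $d=H^3$ and $V=H^0(X,H)$. All pull-backs of $H$ are again denoted by $H$. The statements are unaffected by extending $k$, so we assume $k$ uncountable.

The minimal resolution of $X$ at the generic point of a singular curve is crepant. Spreading these resolutions out and applying \cite{CP}, we obtain a projective resolution $X'\to X$, an isomorphism over the smooth locus, with $K_{X'}=-H+G$, where $G$ is effective and lies over finitely many points. For divisors on $X'$ we set $\pr AB=A\cdot B\cdot H$. Distinct prime divisors pair non-negatively, and the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
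d\,\pr AA\leq\pr AH^2 .
\end{equation}

\begin{lemma}\label{lem:adj}
Let $N$ be a semiample divisor on a smooth projective threefold $Y$. Assume that $K_Y+N\sim G$, with $N$ numerically trivial on every component of $G$. Let $D$ be a prime divisor. Then $D^2\cdot N$ is even, and:
\begin{itemize}
\item[(i)] $D^2\cdot N\geq-2$ if $D\cdot N^2>0$;
\item[(ii)] $D^2\cdot N\geq-2B\cdot D\cdot N$ for every divisor $B$ with $B\cdot D\cdot N>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The parity follows from $\chi(\O_D(N))-\chi(\O_D)=D\cdot N^2-\frac12D^2\cdot N$. On a resolution $Z$ of $D$, adjunction gives $(K_Z+N)\cdot N\leq D^2\cdot N$.

Suppose $N$ is big on $Z$, and contract the $(-1)$-curves orthogonal to it. By the cone theorem, either $K_Z+N$ is then nef, or $(Z,N)$ is a scroll, $(\PP^2,\O(1))$ or $(\PP^2,\O(2))$. In all cases $(K_Z+N)\cdot N\geq-2$. If $N$ is not big on $Z$ and $B\cdot D\cdot N>0$, then $N\equiv\kappa\Phi$, with $\Phi$ an integral fiber of a fibration. We have $K_Z\cdot\Phi\geq-2$ and $B\cdot\Phi\geq1$, which gives (ii).
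\end{proof}

The next lemma is Ramanujam's, over a possibly imperfect field.

\begin{lemma}\label{lem:ram}
Let $T$ be a regular integral projective surface over a field $\KK$. Let $D$ be an effective, nef and big divisor containing a curve $C$ with $H^0(\O_C)=\KK$. Then
\[ h^0(K_T+D)\leq h^0(K_T)+1+\tfrac12(K_T+D)\cdot D .\]
If $H^1(\O_T)=0$, then $H^1(T,-D)=0$.
\end{lemma}

\begin{proof}
By the Hodge index theorem, $D_1\cdot D_2>0$ for every decomposition $D=D_1+D_2$ into non-zero effective divisors. Let $\sigma\in H^0(\O_D)$ be neither zero nor a unit, and let $D_1$ be the largest subdivisor on which it vanishes. Then $0<D_1<D$, and $\sigma$ generates $\O_{D_2}(-D_1)$ at all generic points, so $D_1\cdot D_2\leq0$, a contradiction. Thus $H^0(\O_D)$ is a field. It maps to $H^0(\O_C)$, so it equals $\KK$. Both assertions follow by restriction to $D$.
\end{proof}

Finally, we need the sharp form of Miyaoka--Mori bend-and-break, applied to general complete intersection curves.

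\begin{thm}[\cite{JLR}]\label{thm:bb}
Let $Z$ be a normal projective variety of dimension $n$ over $k$ and $A$ an ample $\QQ$-divisor with $K_Z\cdot A^{n-1}<0$. Then $Z$ contains a rational curve $R$ with $A\cdot R\leq(n+1)A^n/(-K_Z\cdot A^{n-1})$.
\end{thm}

\section{Cohomology of pluricanonical bundles}\label{sec:coh}

By Serre duality the cubic polynomial $\chi(mH)$ is odd about $m=-\frac12$. Hence
\begin{equation}\label{eq:rr}
\chi(mH)=\tfrac1{12}m(m+1)(2m+1)d+(2m+1)\chi(\O_X).
\end{equation}
In particular $d$ is even. The main result of this section is:

\begin{proposition}\label{prop:van}
One has $H^1(X,-mH)=0$ for all $m\geq0$, and $\chi(\O_X)=1$. In particular $\dim V\geq\frac d2+3$.
\end{proposition}

We first control the Picard scheme.

\begin{lemma}\label{lem:alb}
Every morphism from $X$ to an abelian variety is constant. Consequently $\dim\Pic^0(X)=0$ and $\chi(\O_X)\geq1$.
\end{lemma}

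\begin{proof}
The first assertion implies the others: the reduced Picard variety of $X$ is abelian since $X$ is normal, and $h^1(\O_X)-h^2(\O_X)\leq\dim\Pic^0(X)$.

Assume that there is a non-constant morphism, and let $N$ be the pull-back of an ample divisor. For some real $t>0$ the class $L=H-tN$ is nef and not ample. Every rational curve $R\subset X$ satisfies $L\cdot R=H\cdot R\geq1$.

\begin{claim}\label{cl:null}
The class $L$ is big on $X$ and on every surface in $X$.
\end{claim}

\begin{proof}[Proof of the claim]
If $L$ is not big, set $Z=X$. Otherwise write $L\sim_\RR\eta H+D$ with $\eta>0$ and $D$ effective. A surface on which $L$ is not big is a component of $D$. Let $Z$ be its normalization, and apply adjunction \cite[\S4.1]{Ko2} to the multiple of $D$ in which it has coefficient one. In both cases $L$ is not big on $Z$, and $-K_Z\equiv bH-cL+\Theta$ with $b\geq1$, $c\geq0$ and $\Theta$ effective.

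Let $n=\dim Z$ and $A=L+\varepsilon H$, with $\varepsilon>0$ small and such that $A$ is proportional to a rational class. Since $L^n=0$ on $Z$, we have $L\cdot A^{n-1}\leq A^n\leq n\varepsilon H\cdot A^{n-1}$. Theorem \ref{thm:bb} gives a rational curve with $L\cdot R\leq(n+1)n\varepsilon/(1-cn\varepsilon)<1$, a contradiction.
\end{proof}

The augmented base locus of a nef $\RR$-divisor is the union of the subvarieties on which it is not big \cite{Bir}. Hence there is a curve $\Gamma$ with $L\cdot\Gamma=0$, necessarily not rational. Moreover, some $L-\varepsilon H$ with $\varepsilon>0$ is a positive multiple of a Cartier divisor $M$ whose base locus is one-dimensional. This locus contains $\Gamma$, as $M\cdot\Gamma<0$. Take general $M_1,\dots,M_r\in|M|$ and set $\Theta=c\sum M_i$, where $c$ is the log canonical threshold at the generic point of $\Gamma$. Then $(K_X+\Theta)\cdot\Gamma<0$. Since $c\leq 2/r$, all coefficients of $\Theta$ are less than $1$ for $r\gg0$.

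Threefold pairs admit dlt modifications in every characteristic \cite[Thm.~9]{Ko3}. That is, there is a projective birational morphism $Y\to X$ such that the sum $\Theta'$ of the strict transform of $\Theta$ and the reduced exceptional divisor is dlt, with $K_Y+\Theta'$ relatively nef. Write the pull-back of $K_X+\Theta$ as $K_Y+\Theta_Y$. By the negativity lemma $\Theta_Y\geq\Theta'$, with equality over the generic point of $\Gamma$. Since $(X,\Theta)$ is not dlt at that point, some exceptional divisor dominates $\Gamma$. Let $Z$ be the minimal resolution of its normalization, and let $Z\to B$ be the Stein factorization of $Z\to\Gamma$, with general fiber $\Phi$. Then $g(B)\geq1$, and by adjunction
\[ K_Z+\Theta_Z\equiv-\lambda\Phi,\qquad\lambda>0,\]
where $\Theta_Z$ is effective and its horizontal coefficients are at most $1$.

In particular $K_Z$ is not pseudoeffective. Contracting $(-1)$-curves, we may assume that $Z$ is a $\PP^1$-bundle over $B$. Let $\xi$ span the extremal ray of $Z$ not containing $\Phi$, so that $(K_Z+\Theta_Z)\cdot\xi<0$. If $\xi^2=0$, then $\xi$ is nef and $K_Z\cdot\xi=(2g(B)-2)\,\xi\cdot\Phi\geq0$, a contradiction. If $\xi^2<0$, we may take $\xi$ to be an integral horizontal curve. Then $(K_Z+\Theta_Z)\cdot\xi\geq(K_Z+\xi)\cdot\xi\geq0$, again a contradiction.
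\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:van}]
We have $H^1(X,-mH)=0$ for $m\gg0$. Assume that this fails for some $m\geq1$, and take the largest such $m$. A non-zero class is then killed by Frobenius. By \cite[II.6.1]{Ko1} it defines a finite flat inseparable cover $\pi:Z_0\to X$ of degree $p$, where $Z_0$ is integral and Gorenstein, $\omega_{Z_0}=\O(-((p-1)m+1)H)$, and $\pi_*\O_{Z_0}$ has a filtration with quotients $\O_X(imH)$, $0\leq i\leq p-1$.

By duality and the maximality of $m$, we have $H^2(X,jH)=0$ for $j\geq m$. The $\Delta$-genus of a polarized variety is non-negative \cite{Fu}, so
\[ \sum_{i=1}^p\chi(imH)\leq h^0(Z_0,mH)\leq pm^3d+3 .\]
By \eqref{eq:rr} and Lemma \ref{lem:alb}, the left side exceeds $\frac1{24}p^2(p+1)^2m^3d+3$, which excludes $p\geq3$. For $p=2$ it exceeds $\frac14m(2m+1)(3m+1)d+3$, which excludes $m\leq2$.

Thus $p=2$ and $m\geq3$. On the normalization $Z$ of $Z_0$ we have $-K_Z\sim(m+1)H+C$, where $C$ is the conductor. Every curve has $H$-degree at least one, so Theorem \ref{thm:bb} gives $-K_Z\cdot H^2\leq4H^3$. Hence $m=3$ and $C=0$, that is, $Z=Z_0$ and $-K_Z\sim4H$. It follows that $H^1(Z,-jH)=0$ for all $j\geq1$, since otherwise the same construction would give a normal cover $Z'$ of $Z$ with $-K_{Z'}\cdot H^2\geq5H^3$. By duality $H^2(\O_Z)=0$, so $\chi(\O_Z)\leq1$. But $\chi(\O_Z)=\chi(\O_X)+\chi(3H)>1$, a contradiction.

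Therefore $H^2(X,mH)=0$ for $m\geq0$, and $\chi(\O_X)\geq1$ forces $H^1(\O_X)=0$.
\end{proof}

\section{The anticanonical system}\label{sec:anti}

Let $\varphi:X\dashrightarrow W$ be the map onto the anticanonical image. Let $\KK$ be a separable closure of the function field of $|H|\times|H|$, let $s,s'\in V\otimes\KK$ be the two generic sections, and let $S\subset X_\KK$ be the divisor of $s$. It suffices to prove Theorem \ref{thm1}(ii) over $\KK$.

\begin{proof}[Proof of Theorem \ref{thm1}(i)--(ii)]
Assume first that $W$ is a curve. The moving part of $|H|$ on $X'$ is then numerically $aF$, where $F$ is a prime divisor moving in a family and $a\geq\deg W\geq\frac d2+2$. Since $a\pr FH\leq d$, we get $\pr FH=1$, and $\pr FF=0$ by \eqref{eq:hodge}. Hence the fixed part has a component $D$ with $\pr FD=1$. By Lemma \ref{lem:adj}, the divisor $A=aF+D$ satisfies $\pr AA\geq2a-2>d$. As $0\leq\pr AH\leq d$, this contradicts \eqref{eq:hodge}.

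So $\dim W\geq2$. Let $Y\to X'$ be a smooth projective model on which the moving part $|M|$ of $|H|$ is free. The member $T\subset Y_\KK$ of $|M|$ given by $s$ is irreducible by Bertini's theorem. It is regular, because the universal member is a projective bundle over $Y$. Let $C\subset T$ be the curve cut by the member of $|M|$ given by $s'$.

If $\dim W=3$, then $\deg W\geq\frac d2$ and $M^3\leq d$. Thus $\deg\varphi\leq2$, and the differential of $\varphi$ has generic rank at least $2$. Hence $C$ is generically smooth, and it is geometrically integral by Bertini's theorem. If $\dim W=2$, then $\deg W\geq\frac d2+1$ and $M^2\cdot H\leq d$. In this case $C$ is a union of $\deg W$ fibers over $\KK$-points, each of $H$-degree one. Each of them is therefore integral, with field of constants $\KK$.

In both cases Lemma \ref{lem:ram} applies to the divisor of $s'$ on $T$. Let $T'$ be the image of $T$ in $X'_\KK$. By adjunction and \eqref{eq:hodge} we have $(K_T+H)\cdot H\leq\pr{T'}{T'}\leq d$. Since $X$ is canonical, $K_T+H-M|_T=(K_Y+H)|_T$ is effective. Therefore
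\begin{equation}\label{eq:count}
\tfrac d2+2\leq\dim V-1\leq h^0(K_T+H)\leq h^0(K_T)+1+\tfrac d2,
\end{equation}
and $H^0(K_T)\neq0$.

The morphism $\mu:T\to S$ is birational onto a component of multiplicity one, so the trace $\mu_*\omega_T\to\omega_S=\O_S$ is injective. Its image contains a non-zero global section, and $H^0(\O_S)=\KK$ by Proposition \ref{prop:van}. Hence the trace is an isomorphism. Thus $S$ is integral. It is normal because $\O_S$ is a $\mu_*\O_T$-module, and it is canonical because $\mu_*\omega_T=\omega_S$. Moreover $h^0(K_T)=1$, so equality holds throughout \eqref{eq:count}.

From $H^1(\O_X)=H^2(X,-H)=0$ we get $H^1(\O_S)=0$. Canonical surface singularities are rational, so $H^1(\O_T)=0$. Lemma \ref{lem:ram} and duality now give $H^1(S,mH)=0$ for all $m$. By induction $H^1(X,mH)=0$ for $m\geq0$, and the rest of (i) follows from Proposition \ref{prop:van} and duality.
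\end{proof}

Since $H^1(\O_T)=0$, the Albanese morphism of $Y$ contracts $T$. Two generic members of $|M|$ meet, so
\begin{equation}\label{eq:alb}
\operatorname{Alb}(X')=0 .
\end{equation}
Let $S'$ be the minimal resolution of $S$. Then $\omega_{S'}$ is trivial and $H^1(\O_{S'})=0$. A divisor $D$ on $S'$ as in Lemma \ref{lem:ram} therefore satisfies
\begin{equation}\label{eq:k3}
H^1(S',D)=0,\qquad h^0(S',D)=\tfrac12D^2+2 .
\end{equation}
This allows us to argue as Saint-Donat does for $K3$ surfaces \cite{SD2}.

\begin{proposition}\label{prop:tri}
One of the following holds:
\begin{itemize}
\item[(a)] $W$ is a surface of minimal degree $a=\frac d2+1$. The map $\varphi$ induces a genus one fibration $S'\to\PP^1$ with fiber $\Phi$ and a section $R$, and $H\sim a\Phi+R$.
\item[(b)] $\varphi$ is a morphism of degree two onto a threefold of minimal degree.
\item[(c)] $H$ is very ample and $X$ is projectively normal.
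\end{itemize}
\end{proposition}

\begin{proof}
The map $V\otimes\KK\to H^0(S',H)$ is onto, so the image $C'$ of $C$ belongs to the moving part of $|H|$ on $S'$.

Let $\dim W=3$. By \eqref{eq:k3} we have $C'^2=d$, so $H\sim C'$ by the Hodge index theorem. Thus $|H|$ has finitely many base points on $X$. Two general members therefore meet in an integral Gorenstein curve of genus $\frac d2+1$. By Theorem \ref{thm1}(i), its canonical ring is the quotient of $\bigoplus H^0(X,mH)$ by two linear forms. The canonical system of such a curve is free, and its canonical ring is generated in degree one if the canonical map is birational, cf.\ \cite{KM}. This gives (b) or (c).

Let $\dim W=2$ and $a=\deg W\geq\frac d2+1$. Then $C'\equiv a\Phi$, where $\Phi$ is the image of one of the fibers making up $C$. From $a^2\Phi^2\leq d$ we get $\Phi^2=0$. So $|C'|$ defines a fibration with fiber $\Phi$, whose base has genus zero and a $\KK$-point. Counting sections gives $a=\frac d2+1$. As $H\cdot\Phi=1$, the fixed part contains a section $R$, and $R^2=-2$. The nef divisor $a\Phi+R$ has square $d$, so $H\sim a\Phi+R$ by the Hodge index theorem.
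\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
For the freeness of $|2H|$ we need only treat case (a), and by (i) we may work on $S'$. The base points lie on $R\simeq\PP^1$, and $H^1(S',2H-R)=H^1(S',H+a\Phi)=0$ by \eqref{eq:k3}. So there are none. By (i), the sheaf $\O_X(6H)$ is $0$-regular with respect to $2H$. Hence $8H$ is very ample \cite[Ex.~1.8.22]{Laz}.
\end{proof}

\section{Pencils of low degree}\label{sec:pencils}

From now until the end of the proof of Theorem \ref{thm2} we assume
\begin{equation}\label{eq:ass}
d\geq68\qquad\text{and}\qquad d\neq70 .
\end{equation}

By a \emph{pencil} we mean a dominant map $f:X\dashrightarrow\PP^1$ such that $k(\PP^1)$ is algebraically closed in $k(X)$. Its general member is integral. We denote the class of the latter on $X'$ by $F$, and call $e=\pr FH$ the \emph{degree} of the pencil. By \eqref{eq:hodge} and the parity in Lemma \ref{lem:adj}, we have $\pr FF=0$ whenever $e\leq11$.

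By \eqref{eq:alb}, every dominant rational map from $X$ to a curve factors through a pencil, and $\Pic(X')$ is countable. A surface through a very general point of $X$ therefore moves in a linear system. If it has degree $h$, then $X$ has a pencil of degree at most $h$.

Suppose that $|H|$ is free and $e\leq11$. Then $S'$ is the divisor of $s$ on $X'_\KK$, and $f$ restricts to a morphism on $S'$. Its general fiber $\Phi$ has arithmetic genus one. It is geometrically integral, by Bertini's theorem and because the differential of $\varphi$ has generic rank at least $2$.

The aim of this section is to prove:

\begin{proposition}\label{prop:pencil}
Under assumption \eqref{eq:ass}, the divisor $H$ is very ample, the ideal of $X$ is generated by quadrics, and every pencil on $X$ has degree at least $6$.
\end{proposition}

Each way in which this can fail produces a pencil with $e\leq5$. Indeed, all varieties of minimal degree occurring here are scrolls \cite{EH}.

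In case (a) of Proposition \ref{prop:tri} we take the pencil induced by the ruling of $W$, which restricts to the given fibration of $S'$. Some hyperplane contains at least $\frac a2$ rulings, so $e\leq 2d/a<4$. In case (b) the ruling gives a pencil with $e\leq2$. In case (c), suppose that the ideal is not generated by quadrics. By Petri's theorem \cite{SD1} it is generated by quadrics and cubics, and the quadrics through a general curve section cut out a surface scroll. The quadrics through $X$ then cut out a scheme whose four-dimensional part is a scroll containing $X$. Its ruling gives a pencil with $e\leq3$.

For the rest of the section we fix a pencil $f$ with $e\leq5$, taking the one just described in case (a), and we derive a contradiction. We shall write equations for $X$ over $\PP^1$ and compare their degrees with the singularities of the generic fiber. For $e\leq3$ this method is used in characteristic zero in \cite{JR,PCS}.

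\subsection*{The relative anticanonical algebra}

Let $\Gamma$ be a prime divisor on $X'$ with $n=\pr F\Gamma>0$. Then $\pr\Gamma\Gamma\geq-2n$ by Lemma \ref{lem:adj}. If $\pr H\Gamma<n$, then $A=(n+1)F+\Gamma$ satisfies $\pr AA\geq2n^2$ and $\pr AH\leq6n+4\leq10n$, contradicting \eqref{eq:hodge}. Hence $\pr H\Gamma\geq\pr F\Gamma$ for every prime divisor $\Gamma$.

Applying this to exceptional divisors, and using $\pr FF=0$, we see that $f$ is a morphism outside a finite subset of $X$. So the normalized graph $X^+$ of $f$ is small over $X$. It has canonical singularities, and $-K_{X^+}=H$ is ample over $\PP^1$.

The divisor $H-\Phi$ is nef on $S'$. This is clear in case (a). In the other cases the computation above applies, because a curve $\Gamma\subset S'$ with $n=\Phi\cdot\Gamma>0$ has $\Gamma^2\geq-2h^0(\O_\Gamma)\geq-2n$. In particular $f$ is a morphism on $S$. The divisor of $s$ on $X^+_\KK$ is thus finite and birational over $S$, and we identify it with $S$. It follows that $e=H\cdot\Phi$, so $e=1$ precisely in case (a).

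We now work over $\KK$, and set $\R=\bigoplus_{m\geq0}f_*\O_{X^+}(mH)$ and $\E=\R_1$. Since $h^0(S',H-2\Phi)\geq\frac d2+2-2e>0$, we can apply \eqref{eq:k3} to get $H^1(S',mH-\Phi)=0$ for $m\geq1$. So for $m\geq1$ the bundle $f_*\O_S(mH)$ is globally generated and $R^1f_*\O_S(mH)=0$. All sections lift to $X$, whence
\[ \R/(s)=\bigoplus_{m\geq0}f_*\O_S(mH).\]
In particular
\[ \E=\bigoplus_{i=1}^{e+1}\O(a_i),\qquad a_1\geq\dots\geq a_{e+1}\geq0 .\]
Set $\delta=\sum a_i$. From $h^0(\E)=\frac d2+3$ we get
\begin{equation}\label{eq:delta}
d=2\delta+2e-4,\qquad\text{so that}\qquad\delta\geq36-e .
\end{equation}
Let $x_i$ be the fiber coordinate corresponding to $\O(a_i)$, and give it \emph{weight} $a_i$. A global section of $(\Sym^m\E)(-b)$ involves only monomials of weight at least $b$.

If $e=1$, then $\R/(s)=\bigoplus f_*\O_{S'}(mR)\otimes\O(m\delta)$ is a Weierstrass algebra, and $R^2=-2$. Lifting generators, we see that over each standard affine chart of $\PP^1$ the algebra $\R$ is defined by an equation
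\begin{equation}\label{eq:w1}
w^2+g_1zw+g_3w=z^3+g_2z^2+g_4z+g_6 .
\end{equation}
Here $g_i$ is a local section of $(\Sym^i\E)(-ic)$, with $c=\delta-2$.

If $e\geq2$, let $C\subset S$ be the integral Gorenstein curve cut by $s'$. The algebra $\R/(s,s')$ equals $f_*\omega_C^{m}$ in degree $m\geq2$. In degree one it is a globally generated subsheaf $\E_C\subset f_*\omega_C$ of rank $e-1$ and degree $\delta$. This subsheaf lies in the kernel of the trace $f_*\omega_C\to\O(-2)$, and equals it by comparison of ranks and degrees.

For $e=2$ we have $\omega_C=f^*\O(\delta)$ and $f_*\O_C/\O=\O(-\delta-2)$. So $\R$ is defined over each chart by
\begin{equation}\label{eq:w2}
w^2+g_2w+g_4=0,
\end{equation}
with $g_i$ as above and $c=\frac12(\delta-2)$.

For $e\geq3$, the fibers of $C\subset\PP(\E_C)$ over $\PP^1$ are non-degenerate and arithmetically Gorenstein, with pure resolutions \cite[Thm.~2.1]{CE}, cf.\ also \cite{Sch}. The sequence $s,s'$ is regular on every fiber of $\R$, as the successive quotients are flat. Hence $\R$ is a quotient of $\Sym\E$ with a self-dual relative resolution of the same shape. By adjunction on $C$, its last term is given by the line bundle $\O(\delta-2)$. Explicitly, $\R$ is defined:
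\begin{itemize}
\item for $e=3$, by a cubic in $H^0((\Sym^3\E)(2-\delta))$;
\item for $e=4$, by quadrics $q_i\in H^0((\Sym^2\E)(-b_i))$, with $b_1\geq b_2$ and $b_1+b_2=\delta-2$;
\item for $e=5$, by the Pfaffians of an alternating map $\psi:\B^\vee(\delta-2)\to\B\otimes\E$, where $\B=\bigoplus\O(b_i)$, with $b_1\geq\dots\geq b_5$ and $\sum b_i=2\delta-4$.
\end{itemize}
In the last case we use that the self-duality of a pure resolution is unique up to a scalar. On each fiber it therefore agrees with that of Buchsbaum--Eisenbud \cite{BE}. The Pfaffians generate the ideal on every fiber, which gives the value of $\sum b_i$.

For $p\leq3$ we cannot always complete squares and cubes in \eqref{eq:w1} and \eqref{eq:w2}. The next lemma replaces this step.

\begin{lemma}\label{lem:split}
For $e\leq2$ the generators can be chosen so that all $g_i$ are global sections.
\end{lemma}

\begin{proof}
The generators on the two charts are related by $z=z'+u_2$ and $w=w'+u_1z'+u_3$ if $e=1$, and by $w=w'+u_2$ if $e=2$. Here $u_i$ is a section of $(\Sym^i\E)(-ic)$ over $\PP^1\setminus\{0,\infty\}$.

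Such a section is a linear combination of terms $t^jx^I$, where $t$ is the coordinate on $\PP^1$. The \emph{excess} of a term is the weight of $x^I$ minus $ic$, that is, the degree of the summand in which it lies. Call a term \emph{polar} if it has a pole at both $0$ and $\infty$. Polar terms have negative excess, and products of polar terms are polar. Changing generators on the two charts, we can remove the non-polar terms from $u_1$ and $u_2$, and then from $u_3$.

Assume that the $u_i$ are not all zero. Let $\mu<0$ be the largest number such that all terms of each $u_i$ have excess at least $i\mu$, and let $\bar u_i$ be the part of excess $i\mu$. Denote by $g_i'$ the coefficients on the second chart. Then $g_i'-g_i$ has no polar terms, and it is a weighted homogeneous polynomial of degree $i$ in the $u_j$ and in the $g_j$ with $j<i$.

We show by induction that all terms of $g_i$ and $g_i'$ have excess greater than $i\mu$. By the inductive hypothesis, the part of $g'_i-g_i$ of excess at most $i\mu$ is a polynomial in the $\bar u_j$ alone. It is thus a sum of polar terms, so it vanishes. The parts of $g_i$ and $g_i'$ of excess at most $i\mu$ therefore glue to sections of negative line bundles, and they vanish too.

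The vanishing of these polynomials says that the substitution defined by the $\bar u_i$ preserves the equation $w^2=z^3$, respectively $w^2=0$. In the second case $\bar u_2^2=0$. In the first case
\[ 2\bar u_1=2\bar u_3=0,\qquad\bar u_1^2=3\bar u_2,\qquad3\bar u_2^2=2\bar u_1\bar u_3,\qquad\bar u_3^2=\bar u_2^3 .\]
In every characteristic this forces all $\bar u_i$ to vanish, a contradiction.
\end{proof}

\subsection*{The inequalities}

\begin{proof}[Proof of Proposition \ref{prop:pencil}]
Let $\Sigma$ be the generic fiber of $X_\KK^+\to\PP^1_\KK$. It is geometrically integral, and it is normal with canonical singularities. We do not need it to be geometrically normal, since all linear spaces below are defined over $\KK(t)$. No variable can be eliminated from the equations by a linear change of the $x_i$. Otherwise $\Sigma$ would be a cone over a curve with trivial dualizing sheaf, and its vertex would not be a rational singularity. In each case we contradict \eqref{eq:delta} or \eqref{eq:ass}.

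$\bullet$ {\bf Case $e=1$.} Some $g_i$ involves $x_2$, so $ic\leq(i-1)a_1+a_2$. Hence $6(\delta-2)\leq5a_1+a_2$, and $\delta\leq12$.

$\bullet$ {\bf Case $e=2$.} Some $g_i$ involves $x_3$, so $2\delta-4\leq3a_1+a_3$. By normality the equation is not in $(w,x_1)^2$, so $2\delta-4\leq a_1+3a_2$. Hence $a_2+3a_3\leq8$ and $a_1\leq12$, and $\delta\leq20$.

$\bullet$ {\bf Case $e=3$.} The cubic is not in $(x_1)$, is not in $(x_1,x_2)^2$, and involves $x_4$. So $\delta-2$ is at most each of $3a_2$, $a_1+2a_3$ and $2a_1+a_4$. Adding the three inequalities gives $a_3\leq6$. The second then gives $a_2\leq8$, and the first gives $\delta\leq26$.

$\bullet$ {\bf Case $e=4$.} The quadric $q_1$ is geometrically integral, so $b_1\leq2a_2$ and $b_1\leq a_1+a_3$. The surface $\Sigma$ contains no plane and is not a cone, so $b_2\leq2a_3$ and $b_2\leq a_1+a_5$.

Let $\ell$ be the line $x_1=x_2=x_3=0$. If $\ell\not\subset\Sigma$, then $b_2\leq2a_4$. If $\ell\subset\Sigma$, then $\Sigma$ is regular at the generic point of $\ell$. So $q_1$ and $q_2$ have independent linear parts there, which gives $b_1\leq a_1+a_4$ and $b_2\leq a_2+a_4$. In both cases $\delta-2=b_1+b_2$ is at most each of
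\[ 2a_2+2a_3,\qquad a_1+2a_2+a_5,\qquad a_1+2a_3+a_4,\qquad a_1+a_2+2a_4 .\]
The last three bounds yield $a_3+a_4\leq a_2+2$, $a_2\leq a_3+2$ and $a_3\leq a_4+2$. Hence $a_4\leq4$, $a_3\leq6$ and $a_2\leq8$, and the first bound gives $\delta\leq30$.

$\bullet$ {\bf Case $e=5$.} For $i<j$ set $c_{ij}=\delta-2-b_i-b_j$. If $a_l<c_{ij}$, then all $\psi_{i'j'}$ with $i'\geq i$ and $j'\geq j$ lie in the span of $x_1,\dots,x_{l-1}$. We claim that
\begin{equation}\label{eq:c}
c_{12}\leq a_6,\quad c_{13}\leq a_5,\quad c_{14},c_{23}\leq a_4,\quad c_{15},c_{24}\leq a_3,\quad c_{25},c_{34}\leq a_2 .
\end{equation}
The first two hold because the entries of $\psi$ span all linear forms. If one of the others failed, $\Sigma$ would contain a locus of dimension at least two lying in a hyperplane, which is impossible. These loci are the following.
\begin{itemize}
\item For $c_{14}$ and $c_{23}$: the plane $x_1=x_2=x_3=0$.
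\item For $c_{15}$: the locus in $x_1=x_2=0$ cut by the only remaining Pfaffian.
\item For $c_{24}$: the locus $x_1=x_2=\psi_{23}=0$.
\item For $c_{25}$: the locus in $x_1=\psi_{15}=0$ cut by the only remaining Pfaffian.
\item For $c_{34}$: the locus in $x_1=0$ where $(\psi_{ij})_{i\leq2,\,j\geq3}$ has rank at most one.
\end{itemize}

If a list of five pairs $ij$ contains each index twice, the corresponding $c_{ij}$ add up to $\delta-2$. Each such list thus gives an inequality between the $a_i$.

Assume $\psi_{45}\neq0$, so that $c_{45}\leq a_1$. We obtain
\[
\begin{array}{ll}
(14,15,23,25,34):& a_1+a_5+a_6\leq a_2+a_4+2,\\
(12,13,25,34,45):& a_3+a_4\leq a_2+2,\\
(13,15,23,24,45):& a_2+a_6\leq a_3+2,\\
(13,14,23,25,45):& a_3+a_6\leq a_4+2 .
\end{array}
\]
Hence $a_4\leq4$, $a_3\leq6$, $a_2\leq8$ and $\delta\leq2a_2+a_3+2a_4+2$. As $\delta\geq31$, we must have $(a_2,a_3,a_4)=(8,6,4)$. The last three inequalities are then equalities, and so are the bounds used to derive them. Thus $c_{14}=c_{23}=4$, $c_{15}=6$ and $c_{25}=c_{34}=8$. The first list gives $\delta=32$, that is, $d=70$, contrary to \eqref{eq:ass}.

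Assume $\psi_{45}=0$. No Pfaffian is reducible, so $\psi_{35}\neq0$ and $c_{35}\leq a_1$. The linear space on which the six forms $\psi_{ij}$ with $i\leq3$, $j\geq4$ vanish lies in $\Sigma$, and three of the five Pfaffians vanish doubly along it. By normality it is at most a point, so the six forms span a space of dimension at least five. Hence $c_{14}\leq a_5$ and $\min\{c_{15},c_{24}\}\leq a_4$. We obtain
\[
\begin{array}{ll}
(14,15,23,25,34):& a_1+a_6\leq a_2+2,\\
(12,14,24,35,35):& a_2+a_4\leq a_1+2,\\
(14,15,23,24,35):& a_2+a_6\leq a_4+2 .
\end{array}
\]
Hence $a_4+a_6\leq4$, $a_2\leq6$ and $a_1\leq8$, and $\delta\leq28$.
\end{proof}

\section{Lines through a general point}\label{sec:lines}

We now identify $X$ with its anticanonical image. The following statement is immediate in characteristic zero. For $p=2$ it fails without \eqref{eq:ass}: the reduced fibers of the conic bundle $\sum x_iy_i^2=0$ in $\PP^2\times\PP^2$ are lines.

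\begin{proposition}\label{prop:lines}
Under assumption \eqref{eq:ass}, a general point $x\in X$ lies on no line. If $E$ is the exceptional divisor of the blow-up of $x$, then $|H-2E|$ is base point free.
\end{proposition}

\begin{proof}
The first assertion implies the second. Indeed, take affine coordinates centered at $x$, and write a quadric containing $X$ as $\ell+q$, with $\ell$ linear and $q$ quadratic. Then $\ell|_X$ vanishes doubly at $x$, with quadratic term $-q|_{T_xX}$. The common zeros of these quadratic terms in $\PP(T_xX)$ are the lines through $x$. If there are none, then $X\cap T_xX=\{x\}$, and the forms $\ell$ generate $H-2E$ everywhere.

Assume that some reduced irreducible component $B$ of the scheme of lines covers $X$. Set $\Lambda=k(B)$, and let $\U\subset V^\vee\otimes\Lambda$ be the two-dimensional subspace defining the generic line $L$.

\begin{claim}\label{cl:double}
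One has $p=2$ and $\dim B=2$. There is a plane $\Pi$, defined over the subfield $\Lambda^2$ of squares, such that $X\cap\Pi=2L$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that the evaluation map of the family is separable. Then it is generically \'etale over a suitable smooth surface in $B$. As $X$ is canonical, the ramification formula gives $-2\geq K_X\cdot L=-1$, which is absurd.

The derivations of $\Lambda$ give a subspace of $\Hom(\U,(V^\vee\otimes\Lambda)/\U)$ of dimension $\dim B\geq2$. By inseparability, any two of its elements take proportional values on every vector. Two independent maps with this property have the same one-dimensional image. So $\dim B=2$, and the subspace is $\Hom(\U,\Pi/\U)$ for a three-dimensional space $\Pi$, which we identify with the corresponding plane.

Choose a basis $\sigma_1,\sigma_2$ of $\U$, a vector $n\in\Pi\setminus\U$, and derivations $D_1,D_2$ with $D_i\sigma_j\equiv\delta_{ij}n$ modulo $\U$. Modulo $\Pi$ we have $D_2n\equiv D_2D_1\sigma_1\equiv D_1D_2\sigma_1\equiv0$, and likewise $D_1n\equiv0$. Thus $\Pi$ is stable under all derivations, so it is defined over $\Lambda^p$.

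In suitable coordinates on $\Pi$ defined over $\Lambda^p$, the line $L$ is $y_0=\lambda_1y_1+\lambda_2y_2$, and $d\lambda_1,d\lambda_2$ are independent. By Proposition \ref{prop:pencil}, $X$ is not covered by planes. Hence some quadric through $X$ restricts to a non-zero form on $\Pi$. Every such form has coefficients in $\Lambda^p$ and vanishes on $L$, so it is divisible by the irreducible polynomial $y_0^p-\lambda_1^py_1^p-\lambda_2^py_2^p$. The claim follows.
\end{proof}

The claim applies to every covering component. So the scheme of lines through $x$ is finite and non-reduced at each point. It is cut out by conics in $\PP^2$, so it has at most two points.

Write the generic point of $L$ as $y=(y_0:1:z)$, with $y_0=\lambda_1+\lambda_2z$. The universal line has function field $\Lambda(z)$. Set $\partial=z\partial_{\lambda_1}+\partial_{\lambda_2}$. Then $\partial^2=0$, and the kernel of $\partial$ is the subfield $\Lambda^2(z,y_0)$ of index two. This subfield contains $k(X)$. It is the function field of the regular conic $y_0^2+\mu_1y_1^2+\mu_2y_2^2=0$ over $\Lambda^2$, where $\mu_i=\lambda_i^2$.

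Replace $B$ by a resolution, and let $\alpha$ be the Pl\"ucker class on it. Let $Y$ be a smooth projective model of $\Lambda^2(z,y_0)$ with morphisms to $X$ and to the Frobenius twist of $B$. We write $\kappa$ for the Iitaka dimension.

\begin{claim}\label{cl:kappa}
One has $\kappa(K_Y+H)\leq0$.
\end{claim}

\begin{proof}[Proof of the claim]
We first show that $Y\to X$ is separable. The vector $y$ and its derivatives with respect to $y_0$ and $z$ span $\Pi$. The third derivation $z^2\partial_{\mu_1}+\partial_{\mu_2}$ of $k(Y)$ sends $y$ to $z^2v_1(y)+v_2(y)$ modulo $\Pi$, where $v_i$ is the $\Lambda^2$-linear map expressing the derivative of $\Pi$ along $\partial_{\mu_i}$. The functions $1,z,y_0,z^2,z^3,z^2y_0$ are independent over $\Lambda^2$. So if $Y\to X$ were inseparable, we would have $v_1=v_2=0$. Then $\Pi$ and $X\cap\Pi$ would be defined over $\Lambda^4$, and $L$ over $\Lambda^2$. This is impossible, as the Pl\"ucker coordinates of $L$ generate $\Lambda$.

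Hence $Y\to X$ has degree at most two. If it is birational, then $K_Y+H$ is exceptional and we are done. Let the degree be two. The ratios of sections of multiples of $K_Y+H$ form a field stable under the covering involution. They are constant along the generic conic, on which $K_Y+H$ has degree zero. If one of them is non-constant, then its trace or its norm is a non-constant function on $X$ that is constant along the lines of the family. The general member of the associated pencil has two lines through its general point, so it is a plane or a quadric. This contradicts Proposition \ref{prop:pencil}.
\end{proof}

Let $\rho:P\to Y$ be the normalization of $Y$ in $\Lambda(z)$. It maps birationally to the universal line over $B$. Let $\G$ and $\V$ be the saturated subsheaves of the tangent sheaf of $P$ spanned by $\partial$ and $\partial_z$, with divisor classes $\gamma$ and $v$. We omit pull-backs from $B$, and write $A\leq A'$ if $A'-A$ is linearly equivalent to an effective divisor. Then
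\[
\rho^*K_Y\sim K_P-\gamma,\qquad K_B\leq K_P+v,\qquad v\leq2H-\alpha,\qquad 2\gamma+2v\leq-K_P .
\]
The first relation is the canonical class formula for the quotient by a foliation \cite{Ek}. The second comes from the differential of $P\to B$. The third holds because $2H-\alpha$ is the relative tangent class of the universal line. For the fourth, note that $[\partial,\partial_z]=\partial_{\lambda_1}$. So $(\xi,\eta)\mapsto\xi\wedge\eta\wedge[\xi,\eta]$ defines a non-zero map $(\G\otimes\V)^{\otimes2}\to\O(-K_P)$ on the smooth locus. Combining the four relations, we get
\[ 2\rho^*K_Y\geq3K_P+2v\geq3K_B-v\geq3K_B+\alpha-2H .\]
By Claim \ref{cl:kappa}, it follows that $\kappa(3K_B+\alpha)\leq0$.

The universal line maps to $X$ with degree at least two, and $\U^\vee$ extends to a globally generated bundle on $B$. Hence $\alpha^2\geq\alpha^2-c_2(\U^\vee)\geq2d\geq136$.

Now contract successively the $(-1)$-curves on which $3K_B+\alpha$ is negative. The class $\alpha$ stays nef, its square does not decrease, and $\kappa(3K_B+\alpha)$ is unchanged. By the cone theorem there are three outcomes.
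\begin{itemize}
\item $B=\PP^2$ and $\deg\alpha\leq8$. This contradicts $\alpha^2\geq136$.
\item $B$ is ruled, with fibers of $\alpha$-degree at most $5$. Then $X$ is covered by surfaces of degree at most $5$, contradicting Proposition \ref{prop:pencil}.
\item $D=3K_B+\alpha$ is nef. Then $D^2=0$. If $D\not\equiv0$, then $D\cdot\alpha>0$ and $D\cdot K_B<0$, so $\kappa(D)>0$ by Riemann--Roch. Hence $\alpha\equiv-3K_B$ and $\alpha^2=9K_B^2\leq81$, again a contradiction.\qedhere
\end{itemize}
\end{proof}

\section{Lattice points in Newton--Okounkov bodies}\label{sec:NO}

Let $x\in X$ be a smooth point, and let $t_1,t_2,t_3\in\O_{X,x}$ be local coordinates. We order the exponents $u\in\ZZ_{\geq0}^3$ lexicographically, either by $(u_1+u_2+u_3,u_1,u_2)$ or by $(u_1,u_2+u_3,u_2)$. We call these the \emph{first} and the \emph{second order}. For a non-zero section $\sigma$ of a line bundle near $x$, let $\nu(\sigma)$ be the least exponent in its expansion. The Newton--Okounkov body $\Delta$ is the closure of the set of all $\nu(\sigma)/m$ with $\sigma\in H^0(X,mH)$.

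We use the following facts from \cite{KK,LM}. The set $\nu(V)$ has $\dim V$ elements. The body $\Delta$ is convex, of normalized volume $d$. The semigroup of pairs $(m,\nu(\sigma))$ generates $\ZZ^4$, so by \cite[Thm.~1.6]{KK} it contains all sufficiently distant lattice points of the cone over any compact subset of the interior of $\Delta$.

The next lemma needs no finite generation. For related results on toric degenerations in characteristic zero, see \cite{St}.

\begin{lemma}\label{lem:int}
The only possible interior lattice point of $\Delta$ is $\mathbf 1=(1,1,1)$.
\end{lemma}

\begin{proof}
Let $u$ be an interior lattice point and $q$ a large power of $p$. Since $(qu-\mathbf1)/(q-1)$ tends to $u$, there is $\sigma\in H^0(X,(1-q)K_X)$ with $\nu(\sigma)=qu-\mathbf1$. By duality for the $q$-th power Frobenius $\operatorname{Fr}$, the section $\sigma$ defines a map $\operatorname{Fr}_*\O_X\to\O_X$ on the smooth locus. If $\sigma=\sum c_at^a(dt_1\wedge dt_2\wedge dt_3)^{1-q}$, then the image of $1$ is
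\[ \sum_{b\in\ZZ_{\geq0}^3}c_{\,qb+(q-1)\mathbf1}^{1/q}\;t^b,\]
cf.\ \cite[\S1.3]{BK}. This function is non-zero, with least exponent $u-\mathbf1$. It is constant, because $X$ is normal and projective. Hence $u=\mathbf1$.
\end{proof}

Let $\e_1,\e_2,\e_3$ be the standard basis of $\ZZ^3$, and let $\T_n$ be the standard $n$-simplex.

\begin{proposition}\label{prop:poly}
Assume \eqref{eq:ass}, and let $Q$ be a lattice polytope with $\nu(V)\cup\T_3\subset Q\subset\Delta$. Then one of the following holds:
\begin{itemize}
\item[(i)] $Q$ has lattice width one;
\item[(ii)] an affine lattice surjection $\ZZ^3\to\ZZ^2$ maps $Q$ into $2\T_2$;
\item[(iii)] $d=72$, $\nu(V)=Q\cap\ZZ^3$ and $Q=\Delta=\conv(0,n_1\e_1,n_2\e_2,n_3\e_3)$, where $(n_1,n_2,n_3)$ is a permutation of $(6,6,2)$ or $(12,3,2)$.
\end{itemize}
\end{proposition}

\begin{proof}
The polytope $Q$ has at least $\frac d2+3\geq37$ lattice points. Suppose that none of them is interior. By the classification in \cite{AWW,AKW}, which is partly computer assisted, $Q$ satisfies (i) or (ii), or it is contained in one of twelve maximal polytopes. One of these is $\conv(0,2\e_1,3\e_2,6\e_3)$, with $23$ lattice points. The others have normalized volume at most $32$, hence at most $35$ lattice points. So (i) or (ii) holds.

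Otherwise $Q$ has exactly one interior lattice point, by Lemma \ref{lem:int}, and $b\geq\frac d2+2$ lattice points on its boundary. Triangulate the boundary using all of these. There are $2b-4\geq d$ triangles, and the cone over each from the interior point has normalized volume at least one. As $\Delta$ has normalized volume $d$, equality holds everywhere. Thus $Q=\Delta$ is reflexive and $\nu(V)=Q\cap\ZZ^3$.

The complex toric variety of $Q$ is a canonical Gorenstein Fano threefold of degree $d$. Over the complex numbers, the only degrees above $64$ are $66$, $70$ and $72$, and the last occurs only for $\PP(1,1,1,3)$ and $\PP(1,1,4,6)$ \cite{Pr1,Kar}. So $d=72$ by \eqref{eq:ass}, and $Q$ is the anticanonical simplex of one of these spaces. Since $\T_3\subset Q\subset\RR^3_{\geq0}$, the origin is a smooth vertex with edges along the axes. This gives (iii).
\end{proof}

\section{The degree bound}\label{sec:proof}

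We keep assumption \eqref{eq:ass}, and let $x\in X$ be very general. By Proposition \ref{prop:lines}, the divisor $H-\tau E$ is ample on the blow-up of $x$ for $0<\tau<2$.

\begin{lemma}\label{lem:mult}
If a member of $|H|$ has multiplicity $j$ at $x$ and $d\leq12j-10$, then $X$ has a pencil of degree at most $11$.
\end{lemma}

\begin{proof}
We have $j\geq7$. Some component $D$ of the member has degree $h$ and multiplicity $m\geq1$ at $x$, with $h/m\leq d/j<12$. It suffices to show that $h\leq11$. Assume $h\geq12$, so that $m\geq2$. View $D$ on $X'$ and set $\sigma=\pr DD$, so that $d\sigma\leq h^2$.

We apply Lemma \ref{lem:adj} on the blow-up of $X'$ at $x$, with $N=H-2E$ and $\widetilde D=D-mE$. We have
\[ \widetilde D^2\cdot N=\sigma-2m^2,\qquad\widetilde D\cdot N^2=h-4m,\qquad E\cdot\widetilde D\cdot N=2m .\]
If $h=4m$, then $m\geq3$ and $\sigma\geq2m^2-4m\geq\frac23m^2$. This contradicts $d\sigma\leq16m^2$. So $h>4m$ and $\sigma\geq2m^2-2$, which gives
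\[ \Bigl(2-\frac2{m^2}\Bigr)j^2\leq d\leq12j-10 .\]
The only solution is $(j,m,d)=(7,2,74)$. But then $h\leq21$ and $h^2\geq6\cdot74=444$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:exist}
Either $X$ has a pencil of degree at most $11$, or $d=72$ and $X$ has a pencil of degree $12$ with $H-6F$ effective.
\end{lemma}

\begin{proof}
Use the first order at $x$. For rational $0<\tau<2$ and $m$ large and divisible, the sections of $m(H-\tau E)$ restrict onto all forms of degree $m\tau$ on $E$. Hence $2\T_3\subset\Delta$. We apply Proposition \ref{prop:poly} to $Q=\conv(\nu(V)\cup2\T_3)$, which has width at least two.

In case (ii), the vertices of $2\T_3$ map to points of $2\T_2$ that are congruent modulo $2$ and not collinear. These are the three vertices, so the projection contracts an edge of $2\T_3$. If the edge did not contain the origin, $Q$ would be $2\T_3$, which has too few lattice points. So it is a coordinate axis, and the sum of the other two coordinates is at most $2$ on $Q$. Thus $\nu(V)$ has at most six points in each total degree, and at most four of total degree at most one. If $j$ is the largest total degree, we get $\frac d2+3\leq4+6(j-1)$. Lemma \ref{lem:mult} applies.

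In case (iii) with $(12,3,2)$, Lemma \ref{lem:mult} applies with $j=12$. In case (iii) with $(6,6,2)$, the sections of multiplicity at least $6$ at $x$ form a subspace $V_6\subset V$ of dimension $7$. Polynomials of degree $m$ in $V_6$ have their values on an edge of $mQ$, so they span a space of dimension at most $6m+1$. Hence $V_6$ maps $X$ onto a non-degenerate curve in $\PP^6$. The associated pencil has $H-6F$ effective, so its degree is at most $12$.
\end{proof}

\begin{lemma}\label{lem:span}
Let $\Sigma$ be a general member of a pencil of degree $e\leq11$, and let $r$ be the dimension of the image of $V$ in $H^0(\Sigma,H)$. Then $r=e+1$.
\end{lemma}

\begin{proof}
We have $e\geq6$ by Proposition \ref{prop:pencil}. If $r\geq e+2$, then $\Sigma$ has minimal degree and is a scroll, contradicting Proposition \ref{prop:lines}.

Conversely, $\frac d2+3-r=h^0(X',H-F)\leq h^0(S',H-\Phi)$. Let $|M|$ be the moving part of $|H-\Phi|$ on $S'$, so that $H\cdot M\leq d-e$. Since $h^0(S',H-2\Phi)\geq\frac d2+2-2e>0$, some member of $|M|$ contains a general fiber $\Phi$. If $M^2>0$, then \eqref{eq:k3} and the Hodge index theorem give
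\[ h^0(M)\leq\frac{(d-e)^2}{2d}+2<\frac d2+3-e .\]
If $M^2=0$, then $M$ is a multiple of $\Phi$, and $h^0(M)\leq d/e<\frac d2+3-e$. In both cases $r>e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The two weighted projective spaces are Fano threefolds of degree $72$. Since $d$ is even, it suffices to show that under assumption \eqref{eq:ass} the threefold $X$ is one of them.

Fix a pencil as in Lemma \ref{lem:exist}, and choose the very general point $x$ anew. Let $\Sigma$ be the member through $x$. Take for $t_1$ a coordinate on the base of the pencil, and use the second order. The argument of Lemma \ref{lem:exist}, applied on $\Sigma$, shows that $\{0\}\times2\T_2\subset\Delta$. Let $Q$ be the convex hull of this triangle and $\nu(V)$.

If $\sigma\in V$ vanishes on $\Sigma$, then $\sigma/t_1\in V$. So $\nu(V)$ consists of $r$ columns in the direction $\e_1$, based on the plane $u_1=0$, where $r$ is the dimension of the image of $V$ in $H^0(\Sigma,H)$. Let $n_1$ be the largest integer with $H-n_1F$ effective. Each column has at most $n_1+1$ points, and $n_1\e_1\in\nu(V)$ because $x$ is general.

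We claim that $r\geq7$ and $n_1\geq3$. If $e\leq11$, then $7\leq r\leq12$ by Lemma \ref{lem:span}. As $\dim V\geq37$, some column has at least four points. If $e=12$, then $n_1=6$ and $h^0(H-6F)=1$. So only one column has seven points, and $39\leq7+6(r-1)$ gives $r\geq7$.

Since $Q$ contains $3\e_1$ and $\{0\}\times2\T_2$, it does not have width one. A lattice projection into $2\T_2$ would have to contract the segment $[0,3\e_1]$, and this would give $r\leq6$. So we are in case (iii) of Proposition \ref{prop:poly}.

The face $u_1=0$ of $Q$ lies in the Newton--Okounkov body of $H|_\Sigma$, so $n_2n_3\leq e$. On the other hand $n_1e\leq d=n_1n_2n_3$. Hence $n_2n_3=e\leq12$, and $H\sim n_1\Sigma$ as Weil divisors on $X$. Up to exchanging the last two indices, $(n_1,n_2,n_3)$ is $(6,6,2)$ or $(12,3,2)$.

For $i=2,3$ set $w_i=n_1/n_i$. The lattice point $(n_1-w_i)\e_1+\e_i$ lies in $Q$, so it is the value of an element of $V$. Dividing by the equation of $(n_1-w_i)\Sigma$, we obtain $y_i\in H^0(X,w_i\Sigma)$ with $\nu(y_i)=\e_i$. Let $y_0,y_1\in H^0(X,\Sigma)$ have values $0$ and $\e_1$. The $y_i$ are algebraically independent. Give them degrees $1,1,w_2,w_3$. The values of the monomials of degree $n_1$ are exactly the lattice points of $Q$, so these monomials form a basis of $V$. As $H$ is very ample, $X$ is the anticanonical image of $\PP(1,1,w_2,w_3)$. That is, $X\simeq\PP(1,1,1,3)$ or $X\simeq\PP(1,1,4,6)$.
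\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EF}]
The threefold $U$ is smooth near $A$, and the reflexive sheaf $\mathcal N=\O_U(2K_U+2A)$ is trivial on $A$. For $m\geq1$ we have $H^1(A,-mA)=0$, as one sees on the $K3$ cover. Since $H^1(\mathcal N(-mA))=0$ for $m\gg0$, descending induction gives $H^1(\mathcal N(-A))=0$. So the trivialization lifts to a section of $\mathcal N$. Its divisor misses the ample divisor $A$, whence $\mathcal N\simeq\O_U$.

Let $X\to U$ be the associated double cover, which is \'etale over the smooth locus. Then $X$ has isolated canonical singularities, and the preimage $\widetilde A$ of $A$ is a smooth $K3$ surface in $|-K_X|$. From $H^1(\widetilde A,m\widetilde A)=0$ for all $m$ and Serre vanishing, we get $H^2(X,m\widetilde A)=0$ for all $m$. Hence the normal threefold $X$ is Cohen--Macaulay, and it is a Fano threefold of degree $d=2A^3$.

The number $A^3$ is even. If $A^3>32$, then Theorem \ref{thm2} gives $d=72$. Since $\PP(1,1,4,6)$ is singular along a curve, $X\simeq\PP(1,1,1,3)$. An involution of this cone acts on the base $\PP^2$ and fixes a line pointwise. Over each point of that line it acts on an affine line, where it has a fixed point. So it fixes a curve, which must meet $\widetilde A$. This is impossible for the covering involution, which acts freely on $\widetilde A$.
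\end{proof}

\end{document}
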